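\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\n}{\mathsf n}
\newcommand{\pf}{\textbf{Proof.} }
\newcommand{\fin}{\hfill$\blacksquare$\medskip}

\title[Rate functions on Gromov-hyperbolic spaces]{Large deviations on Gromov-hyperbolic spaces: strict convexity, analyticity and moment conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The distance travelled by a non-elementary random walk on a Gromov-hyperbolic space satisfies a large deviation principle without any moment assumption. If the driving measure has exponential moments of all orders, or is symmetric with a finite first moment, we show that the rate function is $C^1$, is strictly convex outside at most two affine end pieces, and also governs the translation length. One exponential moment is not enough for the last statement. For finitely supported walks on $\mathrm{CAT}(-1)$ spaces the strictly convex part is analytic. We also prove a conjecture of Rush on random products in $\SL_2(\RR)$, and disprove a conjecture of Sert on spectral radii.
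\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let a countable group $\Gamma$ act by isometries on a geodesic Gromov-hyperbolic space $(X,d)$, not necessarily proper, with base point $z_0$. Draw independent increments $\omega_1,\omega_2,\dots$ from a probability measure $\mu$ on $\Gamma$ and set
$$\gamma_n=\omega_1\cdots\omega_n,\qquad z_n=\gamma_nz_0,\qquad d_n=d(z_0,z_n).$$
We always assume that $\mu$ is \textbf{non-elementary}: the semigroup generated by its support contains two independent loxodromic elements. Then $d_n/n$ converges almost surely to the rate of escape $l\in(0,\infty]$. The translation length of $g\in\Gamma$ is $\tau(g)=\inf_xd(x,gx)$.

Boulanger, Mathieu, Sert and Sisto \cite[Theorem 1.1]{BMSS} proved that, under a finite exponential moment, $d_n/n$ satisfies a large deviation principle with a convex rate function $I$ vanishing only at $l$. For bounded support they obtained the same principle for $\tau(\gamma_n)/n$ \cite[Theorem 1.3]{BMSS}. They asked whether $I$ is strictly convex, and whether it is analytic \cite[Question C.1]{BMSS}.

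Since then, Gou\"ezel \cite{Gou22} has shown that $\PP(d_n\le\alpha n)$ decays exponentially for every $\alpha<l$, with no moment condition. Aoun, Mathieu and Sert \cite{AMS} found the second order expansion of $I$ at the point $l$. The large deviation principle for the distance has been extended to other actions by Choi \cite{Choi} and Corso \cite{Cor21,Cor26}. The present article concerns the global shape of $I$ and the moments that are really needed.

\subsection{Main results}
Real random variables $\Xi_n$ satisfy the \emph{large deviation principle} (LDP) with a lower semicontinuous rate function $I$ if, for all Borel sets $A$,
\begin{equation}\label{LDP}
-\inf_{\operatorname{int}A}I\le\liminf\tfrac1n\ln\PP(\Xi_n\in A)\le\limsup\tfrac1n\ln\PP(\Xi_n\in A)\le-\inf_{\overline A}I .
\end{equation}
We write $l_{\min},l_{\max}$ for the endpoints of the interval $\{I<\infty\}$, and
$$\Lambda(\lambda)=\lim_{n\to\infty}\tfrac1n\ln\EE e^{\lambda d_n},\qquad \kappa=\sup\{\lambda\ge0:\EE e^{\lambda d_1}<\infty\}.$$
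The measure $\mu$ is \textbf{non-arithmetic} if two products of equally many elements of its support have different stable lengths $\lim_kd(z_0,g^kz_0)/k$. Otherwise $I$ is finite at one point only \cite[Theorem 1.4]{BMSS}. Our strongest statements hold under the condition
\begin{equation}\tag{M}\label{M}
\kappa=\infty,\quad\text{or $\mu$ is symmetric and }\EE d_1<\infty .
\end{equation}

\begin{theorem}\label{main}
For every non-elementary $\mu$, the sequence $d_n/n$ satisfies the LDP with rate function $I(\alpha)=\sup_\lambda(\lambda\alpha-\Lambda(\lambda))$. The zero set of $I$ is $\{l\}$ if $\kappa>0$, and $[l,\infty)$ if $\kappa=0$.

Suppose that $\mu$ is non-arithmetic, and that $\kappa>0$ or \eqref{M} holds. Then there are $\alpha_-<l\le\alpha_+\le\infty$, with $l<\alpha_+$ if $\kappa>0$, such that:
\begin{enumerate}
\item $I$ is $C^1$ and strictly convex on $(\alpha_-,\alpha_+)$;
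\item either $\alpha_+=l_{\max}$, or $\kappa<\infty$ and $I$ is affine of slope $\kappa$ on $[\alpha_+,\infty)$;
\item under \eqref{M}, $I$ is $C^1$ on $(l_{\min},l_{\max})$, and either $\alpha_-=l_{\min}$, or $l_{\min}=0$ and $I$ is affine on $[0,\alpha_-]$.
\end{enumerate}
\end{theorem}

The first paragraph is a short step from \cite{BMSS,Gou22}; the substance lies in the second. The affine piece in (2) is familiar from Cram\'er's theorem. The one in (3) also occurs, see Theorem \ref{affine}.

Our second result removes the bounded support assumption for the translation length.

\begin{theorem}\label{tau}
Under \eqref{M}, $\tau(\gamma_n)/n$ satisfies the LDP with rate function $I$. If $\mu$ is non-arithmetic and $\kappa>0$, then \eqref{LDP} still holds for $\tau(\gamma_n)/n$ whenever $A\subset(\alpha_-,\infty)$.
\end{theorem}

No finite value of $\kappa$ gives the full statement.

\begin{theorem}\label{notau}
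For every $\kappa_0<\infty$ there is a non-elementary measure on a free group, acting on its Cayley tree, such that $\kappa\ge\kappa_0$ and $\tau(\gamma_n)/n$ satisfies no LDP, with any rate function. The same occurs for a Schottky group acting on $\HH^2$.
\end{theorem}

\subsection{Properties of the rate function}
The space $X$ is \emph{strongly hyperbolic} if, after rescaling, its Gromov products satisfy
\begin{equation}\label{strong}
e^{-(x,y)_o}\le e^{-(x,z)_o}+e^{-(z,y)_o}\qquad(x,y,z,o\in X).
\end{equation}
All $\mathrm{CAT}(-1)$ spaces, in particular trees, have this property \cite{NS}. Set
$$\lambda_c=\sup\{\lambda:\Lambda\text{ is constant on }(-\infty,\lambda]\},\qquad\sup\emptyset=-\infty.$$

\begin{theorem}\label{analytic}
If $X$ is strongly hyperbolic and $\mu$ has finite support, then $\Lambda$ is real-analytic on $\RR\setminus\{\lambda_c\}$. If $\mu$ is also non-arithmetic, then $I$ is real-analytic on $(\alpha_-,l_{\max})$.
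\end{theorem}

\begin{theorem}\label{affine}
1. Suppose that the action is proper and cocompact, and that $\mu$ is symmetric with a finite support generating $\Gamma$. Then $\alpha_-=0$, so $I$ is strictly convex on all of $[0,l_{\max}]$.

2. There is a measure on two elements of $\SL_2(\ZZ)$, acting on $\HH^2$, for which $I$ is affine on a non-trivial interval $[0,\alpha_-]$.
\end{theorem}

So strict convexity and analyticity can both fail, but for finitely supported walks on $\mathrm{CAT}(-1)$ spaces they fail only through one affine piece at the origin. The mechanism behind part 2 is Hofbauer's. Mohammadpour and Quas \cite{MQ} found a first order freezing transition of this kind for two parabolic matrices, so we claim no novelty for the phenomenon.

\subsection{Consequences for linear groups}
For random products in $\SL_2(\RR)$, consider $k(t)=\lim\frac1n\ln\EE\|\gamma_n\|^t$. It is analytic near $0$ by Le Page \cite{LP} and for $t>0$ by Guivarc'h and Le Page \cite{GL}. Rush \cite{Rush} determined how far to the left the usual transfer operators keep a spectral gap on H\"older functions. This range can end before $k$ becomes constant, and he conjectured the following statement.

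\begin{corollary}\label{rush}
Let $\mu$ be a compactly supported, strongly irreducible and proximal probability measure on $\SL_2(\RR)$. Then $k$ is real-analytic except possibly at one point, to the left of which it is constant.
\end{corollary}

Sert \cite[Conjecture 6.2]{Sert} conjectured that, for Zariski-dense walks, the Jordan projection satisfies the LDP with the rate function of the Cartan projection. In particular the spectral radius $\rho(\gamma_n)$ would have the large deviations of $\|\gamma_n\|$. In rank one this was proved for finite support in \cite[Corollary 1.6]{BMSS}. Theorem \ref{tau} extends it to countably supported measures satisfying \eqref{M}, and Theorem \ref{notau} refutes it under one exponential moment. In higher rank it fails even for finite support.

\begin{theorem}\label{sert}
For every $d\ge4$ there are $C>0$ and a finitely supported measure on $\SL_d(\ZZ)$, whose support generates a Zariski-dense semigroup of $\SL_d$, such that
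$$\limsup_n\tfrac1n\ln\PP(\rho(\gamma_n)\le C)\ge-\ln6+\tfrac12\ln2,\qquad
\lim_{\varepsilon\to0}\limsup_n\tfrac1n\ln\PP(\|\gamma_n\|\le e^{\varepsilon n})\le-\ln6 .$$
Hence $\frac1n\ln\rho(\gamma_n)$ and $\frac1n\ln\|\gamma_n\|$ do not satisfy the LDP with a common rate function.
\end{theorem}

\section{Detailed presentation of the article}

We work with $\Lambda$ rather than $I$. If $\mu$ is symmetric with a finite first moment, put $\theta=0$ and $\kappa_-=\infty$. Otherwise put $\theta=1$ and $\kappa_-=\kappa$. Let $\lambda_*=\max(\lambda_c,-\kappa_-)$. Section \ref{prelim} contains the proof of the first paragraph of Theorem \ref{main}, which implies $\lambda_c<0$. The rest of that theorem comes from the next result, proved in Section \ref{secconvex}.

\begin{theorem}\label{laplace}
The function $\Lambda$ is $C^1$ on $(\lambda_*,\kappa)$. It is strictly convex there if $\mu$ is non-arithmetic.
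\end{theorem}

\textbf{Proof of (Theorem \ref{laplace} $\Rightarrow$ (1)--(3) of Theorem \ref{main}).}
The derivative $\Lambda'$ maps $(\lambda_*,\kappa)$ homeomorphically onto an interval $(\alpha_-,\alpha_+)$, on which $I'$ is its inverse. We have $\lambda_*<0$, and the left derivative of $\Lambda$ at $0$ is $l$. This locates $l$ and gives (1). If $\kappa=\infty$ or $\alpha_+=\infty$, then $\alpha_+=l_{\max}$. Otherwise the subdifferential of $\Lambda$ at $\kappa$ is $[\alpha_+,\infty)$, which gives (2). Under \eqref{M} we have $\lambda_*=\lambda_c$. If $\lambda_c=-\infty$, then $\alpha_-=l_{\min}$. Otherwise the subdifferential at $\lambda_c$ is $[0,\alpha_-]$. The slopes match at $\alpha_\pm$, and (3) follows.\fin

The key estimate, proved in Section \ref{secpure}, is the following.

\begin{proposition}\label{pure}
Each point of $(\lambda_*,\kappa)\setminus\{0\}$ has a neighbourhood on which, for some $C$ and all $n$,
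$$C^{-1}e^{n\Lambda(\lambda)}\le\EE e^{\lambda d_n}\le Ce^{n\Lambda(\lambda)} .$$
\end{proposition}

For $\lambda>0$ this is the usual consequence of quasi-multiplicativity, as for matrix norms in \cite{FK}. For $\lambda<0$ the weight $e^{\lambda d_n}$ rewards backtracking. We show that the path can nevertheless be cut near any given time after removing an almost closed loop, and that long loops are exponentially costly as soon as $\lambda>\lambda_c$.

Section \ref{secanalytic} turns this into an exact renewal structure with exponential tails. The overall scheme is that of Ornstein--Zernike theory (see e.g.\ \cite{CIV}), and the renewal times are a variant of Gou\"ezel's pivotal times \cite{Gou22}. Sections \ref{secaffine}, \ref{sectau} and \ref{secsert} treat the affine piece, the translation length and the spectral radius.

\section{First definitions and preliminary remarks}\label{prelim}

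We write $o=z_0$, $|x|=d(o,x)$, $|g|=|go|$ and $(x,y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$. Positive constants $c,C$ may change from line to line.

\subsection{Basics on random walks}
A word $w\in\Gamma^n$ has $\n(w)=n$ letters. It acts through its product, and defines a path $z_0,\dots,z_n$. The product measure on each $\Gamma^n$ is still denoted by $\mu$. When $\Lambda(\lambda)<\infty$, define
$$dq_\lambda(w)=e^{\lambda|w|-\n(w)\Lambda(\lambda)}d\mu(w),\qquad a_n=q_\lambda(\Gamma^n)=e^{-n\Lambda(\lambda)}\EE e^{\lambda d_n}.$$
By the triangle inequality and Fekete's lemma,
\begin{equation}\label{fekete}
a_na_m\le a_{n+m}\le1\quad(\lambda\le0),\qquad\qquad a_n\ge1\quad(\lambda\ge0).
\end{equation}

By \cite[Proposition A.1]{BMSS}, the support of some $\mu^{*p}$ contains a \emph{Schottky set}. This is a finite set $S$ for which there is $C_0$ such that, for any $x,y\in X$, at least two thirds of the $g\in S$ satisfy $(x,gy)_o\le C_0$. Enlarging $C_0$, we get $\zeta>0$ with
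\begin{equation}\label{schottky}
\mu\{g\in\Gamma^p:|g|\le C_0,\ (x,gy)_o\le C_0\}\ge\zeta\qquad(x,y\in X).
\end{equation}
For $A\subset\Gamma^n$ and $B\subset\Gamma^m$, let $A*B$ be the set of words $ugv$ with $u\in A$, $g\in\Gamma^p$, $v\in B$, $|g|\le C_0$ and $\big||ugv|-|u|-|v|\big|\le3C_0$. Applying \eqref{schottky} to $x=u^{-1}o$ and $y=vo$ gives
\begin{equation}\label{glue}
q_\lambda(A*B)\ge c\,q_\lambda(A)\,q_\lambda(B),
\end{equation}
with $c$ locally uniform in $\lambda<\kappa$.

\begin{lemma}\label{twopoint}
For $s>0$ and $x,y\in X$, we have $\EE e^{-sd(x,\gamma_ny)}\le e^{n\Lambda(-s)+\theta s(|x|+|y|)}$.
\end{lemma}
\pf For $\theta=1$ use \eqref{fekete} and the triangle inequality. If $\mu$ is symmetric, let $\gamma_n'$ be an independent copy of $\gamma_n$. Then
$$\big(\EE e^{-sd(x,\gamma_ny)}\big)^2\le\EE e^{-sd(\gamma_ny,\gamma'_ny)}=\EE e^{-sd(y,\gamma_{2n}y)}\le e^{2n\Lambda(-s)}.$$
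The last step is \eqref{fekete} for the base point $y$, since $\Lambda$ does not depend on the base point.\fin

\subsection{The LDP without moments}
By \cite[Theorem 2.8]{BMSS}, there is a convex rate function $I$ for which $d_n/n$ satisfies the lower bound in \eqref{LDP} for all sets, and the upper bound for bounded sets. Let $I^*$ be its Legendre transform. The lower bound gives $I^*\le\Lambda$. Conversely, fix $m$ and $R$ and glue $k$ words of $m$ letters by means of \eqref{schottky}. With $n=k(m+p)$,
$$\big(\zeta e^{-3C_0|\lambda|}\,\EE[e^{\lambda d_m};d_m\le R]\big)^k\le\EE[e^{\lambda d_n};d_n\le(R+3C_0)n]\le e^{nI^*(\lambda)+o(n)}.$$
Letting $k$, $R$ and $m$ tend to infinity in turn gives $\Lambda\le I^*$. So $\Lambda=I^*$ and $I=\Lambda^*$.

If $\kappa>0$, the full LDP and the zero set are given by \cite[Theorem 1.1]{BMSS}. If $\kappa=0$, then $\Lambda=\infty$ on $(0,\infty)$, because $d_n\ge d_1-d(z_1,z_n)$. So $I$ is non-increasing on $[0,\infty)$ with infimum $-\Lambda(0)=0$, and the upper bound is trivial for unbounded subsets of $[0,\infty)$. Finally $I(l)=0$ if $l<\infty$, and $I>0$ on $[0,l)$ by \cite{Gou22}. This proves the first paragraph of Theorem \ref{main}.

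Since $I(0)>0$, we have $\lambda_c<0$. By convexity, $\Lambda$ is strictly increasing on $(\lambda_c,\kappa)$.

\begin{remark}\label{borel}
Sections \ref{secpure}--\ref{secanalytic} apply unchanged to the Borel measures of Corollary \ref{rush}, acting on $\HH^2$ with $|g|=2\ln\|g\|$. Indeed, such a measure is non-elementary. By compactness of $\overline{\HH^2}$, the Schottky property survives small perturbations of $S$, with a larger constant, so \eqref{schottky} holds. The remaining inputs, $\Lambda'(0)=l>0$ and hence $\lambda_c<0$, are due to Furstenberg and Le Page \cite{LP}.
\end{remark}

\subsection{Basics on hyperbolicity}
Fix $\delta$ such that geodesic triangles are $\delta$-slim. We need a weighted form of the logarithmic divergence of geodesics.

\begin{lemma}\label{broken}
Let $S_1,\dots,S_m$ be geodesics, with $S_k$ joining $x_{k-1}$ to $x_k$. Each point of a geodesic $[x_0,x_m]$ is within $\delta(1+2\log_2k)$ of $S_k$ for some $k$.
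\end{lemma}
\pf Let $y_r=x_{\min(2^r-1,m)}$. Using the triangles $(y_r,y_{r+1},x_m)$ for $r=0,1,\dots$, we find $r$ with $2^r\le m$ such that the point is within $(r+1)\delta$ of $[y_r,y_{r+1}]$. At most $2^r$ segments $S_k$ lie between $y_r$ and $y_{r+1}$, all with $k\ge2^r$. After $r$ bisections we reach one of them, at a further cost $r\delta$.\fin

For each $g\in\Gamma$ fix a geodesic $[o,go]$. Let $N(g)$ consist of $go$ and of its points at integer distance from $o$, so that $\#N(g)\le|g|+2$. The points of $P_i=\gamma_{i-1}N(\omega_i)$ are then $1$-dense in a geodesic $[z_{i-1},z_i]$.

\begin{lemma}[Cutting lemma]\label{cut}
There is $C_1=C_1(\delta)$ with the following property. Given $1\le n<N$, $x\in P_1$ and $y\in P_N$, there are $1\le i\le n<j\le N$, $x'\in P_i$ and $y'\in P_j$ such that
$$d(x',y')\le C_1\ln(1+j-i),\qquad d(x,x')+d(y',y)\le d(x,y)+C_1\ln(1+j-i).$$
\end{lemma}
\pf By connectedness, some $v\in[x,y]$ is within $\delta$ of both $[z_n,x]$ and $[z_n,y]$. Apply Lemma \ref{broken} to $z_n,z_{n-1},\dots,z_1,x$. We get $i\le n$ and $x'\in P_i$ with $d(v,x')\le1+2\delta(1+\log_2(n-i+1))$. Likewise we get $j>n$ and $y'\in P_j$ with $d(v,y')\le1+2\delta(1+\log_2(j-n))$. Both claims follow, since $d(x,y)=d(x,v)+d(v,y)$.\fin

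\section{Purely exponential bounds}\label{secpure}

This section proves Proposition \ref{pure}. If $\lambda>0$, iterating \eqref{glue} gives $a_{k(n+p)}\ge(ca_n)^k$. As $a_N=e^{o(N)}$, we get $a_n\le c^{-1}$, and \eqref{fekete} gives the other bound.

Now let $\lambda=-s$ range over a small compact interval in $(\lambda_*,0)$. We must bound $a_n$ from below. Fix $t$ larger than all these $s$, with $2t-s<\kappa_-$, and $\eta>0$ with $\Lambda(-s)-\Lambda(-t)\ge2\eta$. All constants below are uniform in $s$. Define
$$y_n=e^{-n\Lambda(-s)}\,\EE\sum_{x\in P_1}\sum_{y\in P_n}e^{\theta t(d(z_0,x)+d(y,z_n))-sd(x,y)}\ \ge a_n .$$

\emph{Step 1: upper bounds.} We have $y_1\le C$. For $\theta=0$, this holds because $\sum_{y\in P_1}e^{-sd(x,y)}\le C$ and $\EE d_1<\infty$. For $\theta=1$, it holds because the exponent is at most $(2t-s)|\omega_1|$.

For $n\ge2$, condition on $\omega_1,\omega_n$ and apply Lemma \ref{twopoint} to the other increments. This bounds the double sum by $e^{(n-2)\Lambda(-s)}F(\omega_1)F(\omega_n)$, where $F(g)=(|g|+2)e^{\theta t|g|}$ is integrable. On the event $|\omega_1|,|\omega_n|\le R$ we can use $d(x,y)\ge d(z_1,z_{n-1})-2R$ instead. Hence
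\begin{equation}\label{ya}
y_n\le C\quad(n\ge1),\qquad y_n\le C_R\,a_{n-2}+\varepsilon_R\quad(n\ge2),
\end{equation}
where $\varepsilon_R\to0$ as $R\to\infty$.

\emph{Step 2: cutting.} Let $N=n+m$ with $n,m\ge1$. By Lemma \ref{cut},
$$e^{-sd(x,y)}\le\sum_{i\le n<j}(1+j-i)^C\sum_{x'\in P_i}\sum_{y'\in P_j}e^{-sd(x,x')}\,e^{-td(x',y')}\,e^{-sd(y',y)} .$$
Only the middle factor depends on $\omega_{i+1},\dots,\omega_{j-1}$. By Lemma \ref{twopoint}, its integral in these variables is at most
$$e^{(j-i-1)\Lambda(-t)}e^{\theta t(d(x',z_i)+d(z_{j-1},y'))}.$$
What remains factorizes, so
$$y_N\le\sum_{i\le n<j}(1+j-i)^Ce^{-2\eta(j-i-1)}\,y_i\,y_{N-j+1}.$$
With $b_n=\sum_{i=1}^ne^{-\eta(n-i)}y_i$, this gives a constant $C_2$ such that
\begin{equation}\label{bb}
y_{n+m}\le C_2\,b_nb_m .
\end{equation}

\emph{Step 3: conclusion.} We claim that $b_m>\varepsilon_0:=(1-e^{-\eta/2})/(2C_2)$ for all $m$. Suppose this fails for some $m$. Choose $1<r\le e^{\eta/2}$ with $r^m\le2$, and $A$ such that $y_N\le Ar^{-N}$ for $N\le m$. By \eqref{bb} and induction, for $N>m$,
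$$y_N\le C_2\varepsilon_0Ar^{-(N-m)}(1-e^{-\eta/2})^{-1}\le Ar^{-N}.$$
This contradicts $y_N\ge a_N=e^{o(N)}$, and proves the claim.

As the $y_i$ are bounded, there is $k_0$ such that each interval $[m-k_0,m]$ with $m\ge k_0+2$ contains some $i$ with $y_i\ge c$. Taking $R$ large in \eqref{ya} gives $a_{i-2}\ge c$, and then $a_m\ge a_{i-2}a_1^{k_0+2}$ by \eqref{fekete}. For smaller $m$, use $a_m\ge a_1^m$.\fin

\section{Strict convexity of the rate function}\label{secconvex}

We prove Theorem \ref{laplace}. If $\kappa>0$, the subdifferential of $\Lambda$ at $0$ is $I^{-1}(0)=\{l\}$. So we fix $\lambda\in(\lambda_*,\kappa)\setminus\{0\}$ and write $q=q_\lambda$.

\subsection{Differentiability}
Let $\alpha^-\le\alpha^+$ be the one-sided derivatives of $\Lambda$ at $\lambda$. Let $\nu_n$ be the image of $q|_{\Gamma^n}$ under $w\mapsto|w|/n$. Apply Proposition \ref{pure} at $\lambda+T/n$, for fixed $T$. It shows that $(\nu_n)$ is bounded and tight, and that every limit point $\nu$ satisfies
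$$C^{-1}\le\int e^{T(x-\alpha^\pm)}d\nu(x)\le C\qquad\text{whenever }\pm T>0 .$$
Let $T\to\pm\infty$. The upper bound shows that $\nu$ is carried by $[\alpha^-,\alpha^+]$, and then the lower bound gives $\nu\{\alpha^\pm\}\ge C^{-1}$. Hence $\liminf_n\nu_n(U)\ge C^{-1}$ for every neighbourhood $U$ of $\alpha^+$ or of $\alpha^-$.

For $0<r<1$, apply \eqref{glue} to words of $\lfloor rn\rfloor$ letters with speed near $\alpha^+$ and words of $n-p-\lfloor rn\rfloor$ letters with speed near $\alpha^-$. It follows that $\nu$ has an atom of mass at least $cC^{-2}$ at $r\alpha^++(1-r)\alpha^-$. As $\nu$ is finite, $\alpha^+=\alpha^-$. A differentiable convex function is $C^1$.

\subsection{Strict convexity}
Suppose that $\mu$ is non-arithmetic and that $\Lambda$ is affine near $\lambda$, with slope $\alpha$. Then $\alpha>0$. Put $H(w)=|w|-\alpha\n(w)$. By Proposition \ref{pure} there is $h>0$ with
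\begin{equation}\label{tight}
\int_{\Gamma^n}e^{h|H|}dq\le C\qquad\text{for all }n.
\end{equation}
So, for some $K$, the sets $G_n=\{w\in\Gamma^n:|H(w)|\le K\}$ satisfy $q(G_n)\ge c$.

Some word $v$ in the support has stable length different from $\alpha\n(v)$. Its powers provide $k$ and a set $V\subset\Gamma^k$ with $q(V)>0$ on which $|H-M|\le1$, with $|M|$ as large as we like. The constants below do not depend on $V$.

Let $i$ run over $r$ multiples of an integer $J$ which is large in terms of $V$, and let $N$ be larger still. Put
$$A_i=(G_i*V)*G_{N-i-k-2p}\subset\Gamma^N .$$
Then $c\,q(V)\le q(A_i)\le Cq(V)$. Also $|H|\ge|M|-C$ on $A_i$, so \eqref{tight} gives $q(\bigcup A_i)\le Ce^{-h|M|}$.

A word of $A_i\cap A_j$, with $i<j$, has the form $w=u\,g_1vg_2\,u'\,g_3v'g_4\,u''$, where the $g$'s are gluing words and $v,v'\in V$. The starting and final points of the subpath $u'$ are at bounded distance from $[o,wo]$. Their distances to $o$ are $\alpha i+|v|+O(1)$ and $\alpha j+O(1)$. Since $J$ is large, they appear in this order along the geodesic. Therefore
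$$|w|=|u|+|v|+|u'|+|v'|+|u''|+O(1),$$
and $q(A_i\cap A_j)\le Cq(V)^2$ by Proposition \ref{pure}. By Cauchy--Schwarz,
$$q\Big(\bigcup A_i\Big)\ge\frac{c^2r^2q(V)^2}{Crq(V)+Cr^2q(V)^2}\xrightarrow[r\to\infty]{}\frac{c^2}C .$$
This is a contradiction for large $|M|$.\fin

\section{Analyticity}\label{secanalytic}

We prove Theorem \ref{analytic} and, by Remark \ref{borel}, Corollary \ref{rush}. Rescale $X$ so that \eqref{strong} holds, and let $D\ge1$ bound $|\omega_1|$. Fix $\lambda_0>\lambda_c$ and write $q=q_{\lambda_0}$.

As the steps are bounded, Lemma \ref{cut} gives $C_3$ such that, for $a\le n\le b$, there are $a\le i\le n\le j\le b$ with
\begin{equation}\label{cutb}
\max\big(d(z_i,z_j),\ d(z_a,z_i)+d(z_j,z_b)-d(z_a,z_b)\big)\le C_3\ln(2+j-i).
\end{equation}
(If $n\in\{a,b\}$, take $i=j=n$.)

\subsection{Slow intervals}
\begin{lemma}\label{slow}
There are $\varepsilon\in(0,l)$ and $c,C>0$ with the following property. Let $[i_1,j_1],\dots,[i_r,j_r]\subset[0,N]$ be disjoint, of total length $\ell$. Then
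$$q\{w\in\Gamma^N:d(z_{i_k},z_{j_k})\le\varepsilon(j_k-i_k)\text{ for all }k\}\le C^{r+1}e^{-c\ell}.$$
\end{lemma}
\pf If $\lambda_0>0$, bound $|w|$ by the sum of the displacements over the $r$ intervals and the $r+1$ gaps. Then use $a_n\le C$ and take $\varepsilon<\Lambda(\lambda_0)/\lambda_0$.

Let $\lambda_0=-s\le0$. Starting with $a=0$, let $n$ be the first of the points $i_k,j_k$ that exceeds $a$, and apply \eqref{cutb} with $b=N$. Call $[a,i]$ a \emph{run} and $[i,j]$ a \emph{loop}, then restart from $a=j$. When no such $n$ remains, $[a,N]$ is the last run. There are at most $2r$ loops. Regarding runs $S$ and loops $E$ as subwords, we have
$$|w|\ge\sum_S|S|-C_3\sum_E\ln(2+\n(E)),\qquad|E|\le C_3\ln(2+\n(E)).$$
Each $[i_k,j_k]$ contains at most one non-trivial run, called \emph{inner}, and the rest of it is covered by loops. So, on our event,
$$\sum_{\rm inner}|S|\le\varepsilon\ell+D\sum_E\n(E),\qquad\sum_{\rm inner}\n(S)\ge\ell-\sum_E\n(E).$$
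Put $\eta=\Lambda(-s)-\Lambda(-s-1)>0$, $\vartheta=\eta/(4D)$ and $\eta'=\Lambda(-s)-\Lambda(-s-\vartheta)$. Since $\Lambda$ is $D$-Lipschitz, $0<\eta'\le\vartheta D$. On our event,
$$e^{-s|w|}\le e^{\vartheta\varepsilon\ell}\prod_{\rm other}e^{-s|S|}\prod_{\rm inner}e^{-(s+\vartheta)|S|}\prod_E(2+\n(E))^Ce^{\vartheta D\n(E)-(s+1)|E|}.$$
Take $\varepsilon\le\eta'/(2\vartheta)$. By independence and \eqref{fekete}, the words with a given decomposition have $q$-mass at most
$$e^{-\eta'\ell/2}\prod_E(2+\n(E))^Ce^{-\eta\n(E)/2}.$$
A decomposition is determined by its successive pairs $(n-i,j-n)$. Summing over these proves the lemma.\fin

Fix $T$ so large that $C_3\ln(2+k)\le\varepsilon k$ for $k\ge T$. Call $[i,j]$ \emph{slow} if $j-i\ge T$ and $d(z_i,z_j)\le\varepsilon(j-i)$. If $n$ lies in no slow interval, then $j-i<T$ in \eqref{cutb}, whence
\begin{equation}\label{straight}
(z_a,z_b)_{z_n}\le DT\qquad(a\le n\le b).
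\end{equation}
We group letters into \emph{blocks} $B_1,B_2,\dots$ of $L\ge T$ letters and put $x_k=z_{kL}$. An index $k$ is \emph{good} if neither $(k-1)L$ nor $kL$ lies in a slow interval. Then $B_k$ is \emph{long}, meaning that $|B_k|>\varepsilon L$.

\begin{lemma}\label{gap}
If $T$ is large enough and $L\ge T$, the words of $n$ blocks having no good index $k<n$ have $q$-mass at most $Ce^{-n}$.
\end{lemma}
\pf At least $(n-1)/2$ multiples of $L$ lie in slow intervals. Take every other interval in a minimal cover of these points. We obtain disjoint slow intervals containing at least $(n-1)/4$ multiples of $L$, each containing at least one. A slow interval containing $k$ of them has length at least $kT/2$, so the total length is at least $T(n-1)/8$. By Lemma \ref{slow}, the mass is at most
$$Ce^{-cT(n-1)/16}\Big(1+C\sum_{m\ge T}(m+1)e^{-cm/2}\Big)^{n+1}.$$
This is at most $Ce^{-n}$ for large $T$.\fin

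\subsection{A renewal structure}
Put $K=DT+3C_0+1$, and take $L$ large in terms of $K$. The points $B^{-1}o$ form a totally bounded set. So, up to a null set, we can split the long blocks into finitely many classes of positive measure, labelled by points $\xi\in X$. We do so in such a way that the label $\xi(B)$ of $B$ is within $1$ of $B^{-1}o$. For a word $w$ ending in a long block, $\xi(w)$ is the label of that block.

Given a label $\xi$, we read a word $B_1\cdots B_n$ while keeping a stack of indices. Initially the stack is $(0)$ and $\xi_0=\xi$. For long $B_k$, put $\xi_k=B_1\cdots B_k\,\xi(B_k)$, which is within $1$ of $x_{k-1}$. Step $k$ is as follows.
\begin{enumerate}
\item While the top index $m$ satisfies $(\xi_m,x_k)_{x_m}>K$, remove it. If the stack becomes empty, reject the word.
\item If $B_k$ is long and the top index $m$ satisfies $(x_m,x_k)_{x_{k-1}}\le K$, add $k$.
\end{enumerate}
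Let $\mathcal W(\xi)$ be the set of words that are not rejected and whose last index $n$ is added. Let $\mathcal A(\xi)$ be the subset where the final stack is $(0,n)$. We record three facts.

\emph{(a) Unique factorization.} While $m$ stays in the stack, what happens above it depends only on $\xi(B_m)$ and the later blocks. Cutting at the indices of the final stack therefore identifies $\mathcal W(\xi)$ with the set of sequences $(w_1,\dots,w_k)$ such that $w_1\in\mathcal A(\xi)$ and $w_{i+1}\in\mathcal A(\xi(w_i))$. We call the $w_i$ \emph{pieces}.

\emph{(b) Exponential tails.} By \eqref{straight}, a good index of a non-rejected word is added and never removed. So Lemma \ref{gap} applies to $\mathcal A(\xi)$.

\emph{(c) Primitivity.} For any labels $\xi,\xi'$, the words of $\mathcal W(\xi)$ with two pieces and final label $\xi'$ have positive measure. Indeed, take $B_2$ of label $\xi'$, and a word $v$ of $L-2p$ letters with $|v|>\varepsilon L+2C_0$. This is possible because $\varepsilon<l$. By \eqref{schottky}, choose $g_2$ with $(v^{-1}o,g_2B_2o)_o\le C_0$, and then $g_1$ with $(\xi,g_1vg_2o)_o\le C_0$. For $B_1=g_1vg_2$ we have $(x_0,x_2)_{x_1}\le3C_0$, so the final stack is $(0,1,2)$.

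\subsection{The transfer operator}
By \eqref{strong}, $\varrho(x,y)=e^{-(x,y)_o}$ for $x\ne y$ defines a metric. Let $U_\xi=\{x:(x,\xi)_o\ge K+1\}$ and
$$\sigma(w,x)=d(x,wo)-|x|=|w|-2(x,wo)_o .$$
For $w\in\mathcal A(\xi)$, the two tests of the last step give
$$(\xi,wo)_o\le K,\qquad|w|\ge(w^{-1}o,\xi(w))_o\ge\varepsilon L-K-1 .$$
Let $x,y\in U_\xi$. By \eqref{strong}, $(x,wo)_o\le K+1$ and
$$|\sigma(w,x)-\sigma(w,y)|\le2e^{K+1}\varrho(x,y).$$
Moreover,
\begin{align*}
(w^{-1}x,w^{-1}o)_o&=|w|-(x,wo)_o,\\
(w^{-1}x,w^{-1}y)_o&=(x,y)_o+\tfrac12(\sigma(w,x)+\sigma(w,y)).
\end{align*}
So, for large $L$, the map $w^{-1}$ sends $U_\xi$ into $U_{\xi(w)}$ and contracts $\varrho$ by a factor at most $1/2$. Also $w^{-1}o\in U_{\xi(w)}$. The cocycle identity $\sigma(ww',x)=\sigma(w,x)+\sigma(w',w^{-1}x)$ and a geometric series now give
\begin{equation}\label{dist}
\big|\sigma(w,x)-|w|\big|\le C\qquad(w\in\mathcal W(\xi),\ x\in U_\xi).
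\end{equation}

Consider the Banach space of bounded Borel functions on the disjoint union of the $U_\xi$ which are $\varrho$-Lipschitz on each $U_\xi$. On it define
$$\mathcal K_{u,\lambda}f(x)=\int_{\mathcal A(\xi)}e^{u\n(w)+\lambda\sigma(w,x)}f(w^{-1}x)\,d\mu(w)\qquad(x\in U_\xi),$$
where $w^{-1}x$ is regarded as a point of $U_{\xi(w)}$. By (b) and $|w|\le D\n(w)$, this operator is holomorphic in $(u,\lambda)$ near $(u_0,\lambda_0)$, where $u_0=-\Lambda(\lambda_0)$.

Take real parameters, and let $\mathcal C_a$ be the cone of $f\ge0$ such that $f(x)\le e^{a\varrho(x,y)}f(y)$ on each $U_\xi$. For large $a$ we have $\mathcal K\mathcal C_a\subset\mathcal C_{3a/4}$. By (c), $c\sup f\le\mathcal K^2f\le C\sup f$ for $f\in\mathcal C_a$. Thus $\mathcal K^2$ maps $\mathcal C_a\setminus\{0\}$ to a set of finite diameter for the Hilbert metric of $\mathcal C_a$. By Birkhoff's contraction theorem (see \cite{Liv}), $\mathcal K_{u,\lambda}$ has a simple dominant eigenvalue $\beta(u,\lambda)>0$, isolated in the spectrum, with an eigenfunction bounded away from $0$. By perturbation theory $\beta$ is analytic.

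By \eqref{dist}, $\beta$ is the exponential growth rate in $k$ of $\int e^{u\n(w)+\lambda|w|}d\mu$, taken over the words with $k$ pieces. In particular $\partial_u\ln\beta\ge L$.

We now compare $\beta$ with the series $\sum_ne^{unL}\EE e^{\lambda d_{nL}}$. If the series converges, then $\beta\le1$ by (a). Conversely, suppose $\beta<1$. Cut a word having a good index after its first and its last good block, as $w'w''w'''$. By \eqref{straight}, $w''$ is empty or belongs to $\mathcal W(\xi(w'))$, and $|w|=|w'|+|w''|+|w'''|+O(1)$. No slow interval contains a cutting time. Hence Lemma \ref{gap} applies to $w'$ and to $w'''$, as it does to words without good index. So the series converges if $(u,\lambda)$ is close to $(u_0,\lambda_0)$.

The series converges for $u<-\Lambda(\lambda)$ and diverges for $u>-\Lambda(\lambda)$. Therefore
\begin{equation}\label{implicit}
\beta(-\Lambda(\lambda),\lambda)=1\qquad\text{for $\lambda$ near $\lambda_0$}.
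\end{equation}
By the implicit function theorem, $\Lambda$ is analytic at $\lambda_0$.

It remains to show that $\Lambda''(\lambda_0)>0$ for non-arithmetic $\mu$, since $I'$ is the inverse of $\Lambda'$. Let $\alpha=\Lambda'(\lambda_0)$ and $\phi(t)=\ln\beta(u_0-\alpha t,\lambda_0+t)$. By \eqref{implicit}, $\phi(0)=\phi'(0)=0$ and $\phi''(0)=\Lambda''(\lambda_0)\,\partial_u\ln\beta$. Let $h_t$ be the corresponding eigenfunction and $\psi=\partial_t\ln h_t|_{t=0}$. Let $Q^k(x,dw)$ be the probability on words with $k$ pieces obtained by normalizing $\mathcal K^k_{u_0,\lambda_0}$ by $h_0$, and let $\pi$ be the invariant positive functional of $Q$, with $\pi(1)=1$. Differentiating $\mathcal K^kh_t=e^{k\phi(t)}h_t$ twice gives
$$k\phi''(0)=\pi\Big(x\mapsto\int\big(\sigma(w,x)-\alpha\n(w)+\psi(w^{-1}x)-\psi(x)\big)^2Q^k(x,dw)\Big).$$
We have $\pi(1_{U_\xi})>0$ by (c). So, by \eqref{dist}, $\phi''(0)=0$ would force $|w|-\alpha\n(w)$ to be essentially bounded on every $\mathcal W(\xi)$. Then $\phi\equiv0$ and $\Lambda$ is affine near $\lambda_0$, contrary to Theorem \ref{laplace}.\fin

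\section{The affine part of the rate function}\label{secaffine}

We prove Theorem \ref{affine}. Recall that $\alpha_-$ is the right derivative of $\Lambda$ at $\lambda_c$ when $\lambda_c$ is finite.

\subsection{Hyperbolic groups}
Let $G_r(x,y)=\sum_nr^n\PP(x\gamma_n=y)$, with radius of convergence $R>1$. We use two theorems of Gou\"ezel \cite{Gou14}:
\begin{itemize}
\item $G_r(x,z)\le CG_r(x,y)G_r(y,z)$, uniformly for $r\in[1,R]$ and $y$ on a geodesic from $x$ to $z$ in a fixed Cayley graph;
\item $\PP(\gamma_{2n}=e)\sim cR^{-2n}n^{-3/2}$.
\end{itemize}
The second shows that $G_R(e,e)<\infty$, and that $\eta(r)=\sum_hG_r(e,h)G_r(h,e)$ increases to $\infty$ as $r\to R$. We claim that, for $1\le r<R$,
\begin{equation}\label{green}
\partial_r\big(rG_r(e,g)\big)=\sum_xG_r(e,x)G_r(x,g)\ge c\,|g|\,\eta(r)\,G_r(e,g).
\end{equation}
Work in the Cayley graph. Given a vertex $y$ of a geodesic $[e,g]$ and $h\in\Gamma$, choose $s$ in a fixed Schottky set so that $x=ysh$ satisfies both $(e,x)_y\le C$ and $(g,x)_y\le C$. Then $(g,x)_e$ determines $y$ up to a bounded error, so each $x$ arises from boundedly many pairs $(y,h)$. Using $G_r(a,b)G_r(b,b')\le G_R(e,e)G_r(a,b')$ and the first theorem above, we get
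$$G_r(e,x)G_r(x,g)\ge c\,G_r(e,y)G_r(y,g)\,G_r(e,h)G_r(h,e)\ge c\,G_r(e,g)\,G_r(e,h)G_r(h,e).$$
There are at least $c|g|$ choices of $y$, which proves \eqref{green}. Integrating it gives
$$G_r(e,g)\le R\,G_{r'}(e,g)\,e^{-c|g|\eta(r)(r'-r)}\qquad(1\le r<r'<R).$$

Now $\Lambda\ge-\ln R$, because $\EE e^{\lambda d_n}\ge\PP(\gamma_n=e)$. Equality holds for very negative $\lambda$, because $\PP(\gamma_n=g)\le R^{-n}$ by symmetry. So $\lambda_c$ is finite, $\Lambda(\lambda_c)=-\ln R$, and $\sum_gG_{r'}(e,g)e^{\lambda_c|g|}<\infty$. Letting $r'\to R$, we obtain $\Lambda(\lambda_c+c\eta(r)(R-r))\le-\ln r$. Hence
$$\alpha_-\le\frac{\ln R-\ln r}{c\,\eta(r)(R-r)}\xrightarrow[r\to R]{}0 .$$

\subsection{An example with an affine piece}
Let $\mu$ be carried by $a=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $b=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. It is non-elementary and non-arithmetic. Since $|a^n|=O(\ln n)$, we have $\Lambda\ge\ln\mu(a)$. Take $\mu(a)$ so small that $\Lambda(-2)\ge\ln\mu(b)-2|b|>\ln\mu(a)$. For $s\ge2$ and $u\le-\ln\mu(a)$, put
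$$F_m(u,s)=\sum_{w=ba^{k_1}b\cdots a^{k_m}b}e^{u\n(w)-s|w|}\mu(w).$$
Entrywise, $ba^kb\ge(1+k/3)b^2$. So a term with $k_i=k$ is at most $(1+k/3)^{-4}$ times the corresponding term with $k_i=0$. It follows that $\partial_uF_m\le C(m+1)F_m$. Also $|w|\ge|b^{m+1}|\ge m+1$, so $-\partial_sF_m\ge(m+1)F_m$. Thus $F_m(u+t,s+Ct)\le F_m(u,s)$ for $0\le t\le-\ln\mu(a)-u$.

The series $\sum_mF_m(u,s)$ and $\sum_ne^{un}\EE e^{-sd_n}$ converge together. Therefore
$$\Lambda(-s-Ct)\le\Lambda(-s)-t\qquad\text{for }0\le t\le\Lambda(-s)-\ln\mu(a).$$
This shows that $-\infty<\lambda_c<-2$ and that $\Lambda'\ge1/C$ on $(\lambda_c,-2)$. Hence $\alpha_-\ge1/C$.\fin

\section{Large deviation principle for translation distance}\label{sectau}

\subsection{Proof of Theorem \ref{tau}}
By \cite[Lemma 10.3]{BMSS}, for every $g$ there is $h$ in the Schottky set with $\big|\tau(hg)-|g|\big|\le C$. So
$$\PP(\tau(\gamma_{n+p})\in A+[-C,C])\ge c\,\PP(d_n\in A)$$
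for all $A$, which gives the lower bound in \eqref{LDP}. The upper bound on the right of $l$ follows from $\tau(\gamma_n)\le d_n$.

For deviations from below, recall that any geodesic $[o,go]$ contains a point moved by at most $\tau(g)+C(\delta)$ \cite[Lemma 10.9]{BMSS}. By Lemma \ref{broken}, there are $i\le n$ and $x\in P_i$ such that
\begin{equation}\label{axis}
d(x,\gamma_nx)\le\tau(\gamma_n)+C\ln(1+n).
\end{equation}
Write $x=\gamma_{i-1}y$ with $y\in N(\omega_i)$. Then $d(x,\gamma_nx)=d(\omega_i^{-1}y,wy)$, where $w=\omega_{i+1}\cdots\omega_n\omega_1\cdots\omega_{i-1}$ is independent of $\omega_i$ and has the law of $\gamma_{n-1}$. Since $|\omega_i^{-1}y|+|y|=|\omega_i|$, Lemma \ref{twopoint} gives
$$\EE e^{-s\tau(\gamma_n)}\le n(1+n)^{Cs}\,\EE\big[(|\omega_1|+2)e^{\theta s|\omega_1|}\big]\,e^{(n-1)\Lambda(-s)} .$$
The expectation on the right is finite for $0<s<\kappa_-$. By Markov's inequality,
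$$\limsup\tfrac1n\ln\PP(\tau(\gamma_n)\le\alpha n)\le-\sup_{0\le s<\kappa_-}(-s\alpha-\Lambda(-s)).$$
The supremum equals $I(\alpha)$ for all $\alpha\le l$ under \eqref{M}, and for $\alpha_-\le\alpha\le l$ in the other case.\fin

\subsection{Proof of Theorem \ref{notau}}
Let $\Gamma$ be free on $a,b_1,b_2,c$, and fix $K>0$. For $m\in\{1!,2!,3!,\dots\}$ and $u\in\{b_1,b_2\}^m$, put
$$g_u=u\,c\,u^{-1}a^{-m},\qquad\mu(g_u)=A\,e^{-Km}2^{-m},\qquad\mu(a)=\tfrac12,$$
where $A$ is a normalizing constant. Then $\mu$ is non-elementary and $\kappa=K/3$. Since $\tau(g_ua^m)=1$ for every $u$,
\begin{equation}\label{often}
\PP(\tau(\gamma_{m+1})=1)\ge A\,e^{-(K+\ln2)m}\qquad(m=j!).
\end{equation}

In a product $a^{k_0}g_{u_1}a^{k_1}\cdots g_{u_r}a^{k_r}$, no letter $c$ cancels. Reading the reduced word from the left, we recover $k_0,u_1,k_1,u_2,\dots$ in turn. So the support of $\mu$ generates a free semigroup.

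Suppose such a product has $n$ factors and length at most $\varepsilon n$. Counting the exponents of $c$ and of $a$ gives $r\le\varepsilon n$ and $\sum|u_i|\ge(1-2\varepsilon)n$. Its probability is therefore at most $e^{C\varepsilon n}(4e^K)^{-n}$. The ball of radius $\varepsilon n$ has at most $9^{\varepsilon n}$ elements, so
$$\PP(d_n\le\varepsilon n)\le e^{-(K+2\ln2-C\varepsilon)n}.$$

Now take $n=\lfloor j!\sqrt j\rfloor$. Outside an event of probability at most $Cne^{-K(j+1)!}$, all $n$ increments have length at most $3j!+1=o(n)$. Then \eqref{axis} gives $i$ with $d(z_i,\gamma_nz_i)\le\tau(\gamma_n)+o(n)$. For each fixed $i$, the left side has the law of $d_n$. Hence, along these $n$,
$$\limsup\tfrac1n\ln\PP(\tau(\gamma_n)<\varepsilon n)\le-(K+2\ln2)+C\varepsilon .$$
Any LDP would imply
$$\limsup\tfrac1n\ln\PP(\tau(\gamma_n)\le\varepsilon n/2)\le\liminf\tfrac1n\ln\PP(\tau(\gamma_n)<\varepsilon n).$$
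For small $\varepsilon$ this contradicts \eqref{often}.

If $\Gamma$ is realized as a Schottky group in $\SL_2(\RR)$, displacements and translation lengths change by bounded factors, independent of $K$. The same contradiction follows.\fin

\section{The spectral radius in higher rank}\label{secsert}

We prove Theorem \ref{sert}. The idea is to find a discrete free semigroup containing exponentially many words of bounded spectral radius.

\subsection{A free semigroup in a product}
Let $F$ be free on $a_1,a_2,t$. In $F\times F$ consider the five elements
$$x_i=(a_i,a_i),\qquad y_i=(t^{-1}a_i^{-1}t,\ ta_i^{-1}t^{-1})\quad(i=1,2),\qquad z=(t,t).$$
For each of the $2^m$ words $u=a_{i_1}\cdots a_{i_m}$, we have
\begin{equation}\label{bounded}
x_{i_1}\cdots x_{i_m}\,z\,y_{i_m}\cdots y_{i_1}\,z=(t^2,\ ut^2u^{-1}).
\end{equation}

\begin{lemma}\label{free}
Distinct words in these five elements have distinct products.
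\end{lemma}
\pf The elements $a_{i,r}=t^ra_it^{-r}$ freely generate a normal subgroup of $F$. A word $w$ containing $z$ exactly $R$ times has product $(n_1t^R,n_2t^R)$, with $n_1,n_2$ in this subgroup. A letter preceded by $r\ge0$ occurrences of $z$ contributes $(a_{i,r},a_{i,r})$ to $(n_1,n_2)$ if it is $x_i$, and $(a_{i,r-1}^{-1},a_{i,r+1}^{-1})$ if it is $y_i$.

The letters $a_{i,0}$ in $n_2$ are never cancelled, since their inverses do not occur. Before the first of them come only letters $a_{j,1}^{-1}$, which cannot cancel each other. So the reduced form of $n_2$ starts with $a_{i,0}$ if and only if $w$ starts with $x_i$. In the same way, $n_1$ starts with $a_{i,-1}^{-1}$ if and only if $w$ starts with $y_i$. In the remaining case, $w$ starts with $z$ if $R>0$ and is empty otherwise. The product thus determines the first letter, and we conclude by induction.\fin

\subsection{Zariski density}
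Realize $F$ as a Schottky subgroup of $\SL_2(\ZZ)$. Embed $\Gamma_0=F\times F$ in $\SL_d(\ZZ)$ by $(g_1,g_2)\mapsto(g_1\otimes g_2)\oplus\mathrm{Id}$.

Choose $[v_0],[v_1]\in\PP(\RR^2)$ in distinct orbits of the domain of discontinuity of $F$, and a non-zero linear form $f_0$ vanishing on $v_1$. The most contracted directions of the elements of $F$ accumulate only on the limit set, and so does the orbit of $[v_0]$. Hence $|f_0(gv_0)|\ge c\|g\|$ for all $g\in F$, and $[gv_0]$ stays away from $[v_0]$ for $g\ne1$.

Put $v=v_0\otimes v_0$ and $f=f_0\otimes f_0$, extended by zero. Then $|f(\gamma v)|\ge c\|\gamma\|$ for $\gamma\in\Gamma_0$, so the elements of $\Gamma_0$ are equicontinuous at $[v]$. Moreover $[\gamma v]$ stays away from $[v]$ for $\gamma\ne1$. So there is an open ball $U\ni[v]$ in $\PP(\RR^d)$ whose translates $\gamma U$ are pairwise disjoint, and such that $V=\overline{\Gamma_0U}$ does not meet $\PP(\ker f)$.

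We claim that $\mathcal H=\{h\in\SL_d(\ZZ):hV\subset U\}$ generates the group $\SL_d(\ZZ)$. Let $h\in\SL_d(\ZZ)$ be proximal, with attracting point $h^+$ and repelling hyperplane $h^-$. The group $\SL_d(\ZZ)$ acts minimally on points and on hyperplanes, so it contains $P,Q$ with $Ph^+\in U$ and $QV\cap h^-=\emptyset$. Let $g\in\SL_d(\ZZ)$ satisfy $gh^+\notin h^-$. For all large $N$, the set $\mathcal H$ contains $Ph^NQ$ and $Ph^Ngh^NQ$. So $\langle\mathcal H\rangle$ contains $Q^{-1}hQ$, and then $Q^{-1}gQ$. The condition on $g$ is Zariski-open and non-empty, so every element of $\SL_d(\ZZ)$ is a product of two such $g$. This proves the claim.

Since $\SL_d(\ZZ)$ is finitely generated, a finite subset $\mathcal H_0\subset\mathcal H$ generates it. Let $\mu$ give mass $1/6$ to each of $x_1,x_2,y_1,y_2,z$, and spread the remaining $1/6$ uniformly over $\mathcal H_0$. Its support generates a Zariski-dense semigroup.

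\subsection{The two rates}
Write a word in the support as $w_0h_1w_1\cdots h_kw_k$, with $h_i\in\mathcal H_0$ and $w_i$ words in the five other letters. Its product sends $[v]$ into $w_0U$, and so determines the word $w_0$ by Lemma \ref{free}. By induction, the product and the sequence $(h_1,\dots,h_k)$ together determine the whole word. Hence, for every matrix $g$,
$$\P{}\!\!\!\!\phantom{.}\PP(\gamma_n=g)\le\sum_{k=0}^n(\#\mathcal H_0)^k(6\,\#\mathcal H_0)^{-k}6^{-(n-k)}=(n+1)6^{-n}.$$
At most $(3e^{\varepsilon n})^{d^2}$ integer matrices have norm at most $e^{\varepsilon n}$. This gives the second inequality of Theorem \ref{sert}. By \eqref{bounded},
$$\PP\big(\rho(\gamma_{2m+2})=\rho(t)^4\big)\ge2^m6^{-2m-2},$$
which gives the first. A common rate function $J$ would satisfy both $J(0)\le\ln6-\frac12\ln2$ and $J(0)\ge\ln6$, which is impossible.\fin

\medskip
We end with what our arguments do not decide.

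\textbf{Questions.} Is $I$ analytic on $(\alpha_-,\alpha_+)$ without strong hyperbolicity, or for unbounded support? Can the first moment be dropped from \eqref{M} for symmetric measures? Does Sert's conjecture hold for finitely supported measures on $\SL_3(\RR)$? In Theorem \ref{sert}, does the spectral radius satisfy an LDP with some other rate function?

\begin{thebibliography}{99}
\bibitem{AMS} R. Aoun, P. Mathieu, C. Sert, \emph{Random walks on hyperbolic spaces: second order expansion of the rate function at the drift}, arXiv:2112.14724.
\bibitem{BMSS} A. Boulanger, P. Mathieu, C. Sert, A. Sisto, \emph{Large deviations for random walks on Gromov-hyperbolic spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023); arXiv:2008.02709.
\bibitem{CIV} M. Campanino, D. Ioffe, Y. Velenik, \emph{Ornstein--Zernike theory for finite range Ising models above $T_c$}, Probab. Theory Related Fields 125 (2003).
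\bibitem{Choi} I. Choi, \emph{Random walks and contracting elements I: deviation inequality and limit laws}, arXiv:2207.06597.
\bibitem{Cor21} E. Corso, \emph{Large deviations for irreducible random walks on relatively hyperbolic groups}, arXiv:2110.14592.
\bibitem{Cor26} E. Corso, \emph{Large deviations for random walks generated by countable groups: a unified approach}, arXiv:2610.39033.
\bibitem{FK} D.-J. Feng, A. K\"aenm\"aki, \emph{Equilibrium states of the pressure function for products of matrices}, Discrete Contin. Dyn. Syst. 30 (2011).
\bibitem{Gou14} S. Gou\"ezel, \emph{Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc. 27 (2014).
\bibitem{Gou22} S. Gou\"ezel, \emph{Exponential bounds for random walks on hyperbolic spaces without moment conditions}, Tunis. J. Math. 4 (2022).
\bibitem{GL} Y. Guivarc'h, \'E. Le Page, \emph{Spectral gap properties for linear random walks and Pareto's asymptotics for affine stochastic recursions}, Ann. Inst. Henri Poincar\'e Probab. Stat. 52 (2016).
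\bibitem{LP} \'E. Le Page, \emph{Th\'eor\`emes limites pour les produits de matrices al\'eatoires}, Lecture Notes in Math. 928, Springer, 1982.
\bibitem{Liv} C. Liverani, \emph{Decay of correlations}, Ann. of Math. 142 (1995).
\bibitem{MQ} R. Mohammadpour, A. Quas, \emph{Non-unique equilibrium measures and freezing phase transitions for matrix cocycles for negative $t$}, arXiv:2507.01148.
\bibitem{NS} B. Nica, J. \v Spakula, \emph{Strong hyperbolicity}, Groups Geom. Dyn. 10 (2016).
\bibitem{Rush} T. Rush, \emph{Frostman dimension of Furstenberg measure for $\SL(2,\RR)$ random matrix products}, arXiv:2601.14061.
\bibitem{Sert} C. Sert, \emph{Large deviation principle for random matrix products}, Ann. Probab. 47 (2019).
\end{thebibliography}

\end{document}
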